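\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\PPP}{\mathcal{P}}
\newcommand{\QQQ}{\mathcal{Q}}
\newcommand{\RRR}{\mathcal{R}}
\newcommand{\XXX}{\mathcal{X}}
\newcommand{\YYY}{\mathcal{Y}}
\newcommand{\ZZZ}{\mathcal{Z}}
\newcommand{\tO}{\widetilde O}
\newcommand{\tOm}{\widetilde\Omega}
\newcommand{\step}[1]{\par\smallskip\noindent\textit{#1}\ }

\begin{document}

\title{The Directed Grid Theorem with Exponent 55}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The directed grid theorem of Kawarabayashi and Kreutzer provides a function $f$ for which directed tree-width $f(k)$ forces a cylindrical grid of order $k$ as a butterfly minor. Their function is not elementary. Hatzel, Kreutzer, Milani and Muzi reduced it to a tower of height $22$, and a recent manuscript of Campos, Ibiapina, Lopes, Nogueira and Sau gives a polynomial of degree $20\,031\,568$.

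In this paper we prove the theorem with $f(k)=O(k^{55}\operatorname{polylog}k)$. The proof relies only on standard results, and uses no earlier grid theorem, directed or undirected.

As consequences we obtain improved bounds for Younger's conjecture on packing directed cycles and for brambles of congestion two.
\end{abstract}

\maketitle

\section{Introduction}

Robertson and Seymour \cite{RS} showed that a graph of large tree-width has a large grid minor. Applications of this theorem inherit its bound, so much work has gone into the question of how large the tree-width has to be. Chekuri and Chuzhoy \cite{CC} found the first polynomial bound. Chuzhoy and Tan \cite{CT} lowered the exponent to $9$, and Hajiaghayi \cite{Haj} has announced the exponent $6$, in both cases up to logarithmic factors.

Directed tree-width is due to Reed \cite{Reed} and to Johnson, Robertson, Seymour and Thomas \cite{JRST}, who conjectured that its obstructions are the cylindrical grids. Kawarabayashi and Kreutzer \cite{KK} proved the conjecture with a non-elementary bound. Hatzel, Kawarabayashi and Kreutzer \cite{HKK} obtained a polynomial bound for planar digraphs, and Hatzel, Kreutzer, Milani and Muzi \cite{HKMM} a tower of height $22$ in general. In November 2026, Campos, Ibiapina, Lopes, Nogueira and Sau \cite{CILNS} posted the first polynomial bound for all digraphs, namely $O(k^{20\,031\,568})$. They did not try to optimise the degree, and they report that, because of its length, they have not yet checked the whole proof by hand. Our main result is the following.

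\begin{theorem}\label{thm:main}
There is a constant $c$ such that, for every $k\ge2$, every digraph of directed tree-width at least $c\,k^{55}(\log k)^c$ contains a cylindrical wall of order $k$ as a subgraph, and hence a cylindrical grid of order $k$ as a butterfly minor.
\end{theorem}

We mention two applications. Younger conjectured that a digraph without $k$ disjoint cycles has a feedback vertex set whose size is bounded in terms of $k$. This was proved by Reed, Robertson, Seymour and Thomas \cite{RRST}, and the best bound so far has degree $20\,031\,569$ \cite{CILNS}. A digraph of directed tree-width $d$ has $k$ disjoint cycles or a feedback vertex set of size at most $k(d+1)$ \cite[Lemma 4.2]{AKKW}. Hence Theorem~\ref{thm:main} implies the next statement.

\begin{corollary}
Every digraph has $k$ vertex-disjoint directed cycles or a set of $O(k^{56}\operatorname{polylog}k)$ vertices meeting all directed cycles.
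\end{corollary}

Secondly, a cylindrical grid of order $k$ as a butterfly minor yields a bramble of size $k$ and congestion two (see \cite[Section 1]{CLNS}). For this weaker obstruction, Campos, Lopes, Nogueira and Sau \cite{CLNS} needed directed tree-width $O(k^{96}\log^{23}k)$, so Theorem~\ref{thm:main} improves their bound as well. For congestion eight, the exponent $48$ of \cite{MPRS} remains the smaller one.

\medskip
\noindent\textbf{Organisation and overview of the proof.}
Sections~\ref{sec:prelim} and~\ref{sec:dtw} contain definitions and basic tools. The proof then has three stages, as in \cite{KK,HKMM,CILNS}. Its central object is a \emph{chain}, which is the path of well-linked sets of \cite{HKMM}, itself modelled on \cite{CC}.

In Section~\ref{sec:chain} we find a wide chain of only polylogarithmic length whose end is linked back to its beginning. Following Reed and Wood \cite{RW}, we ask whether certain linkages meet seldom or often. If they meet seldom, random paths form a wall. If two of them meet often, and the meetings can be ordered by a \emph{clock}, a counting argument gives a chain. The loss in this argument is linear in the width and quartic in the length.

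In Section~\ref{sec:closed} we play a cut-matching game along the short chain, with a separate region for each round. Only five routing problems then have to be solved together in any region. The outcome is a wall, or a long chain made of so few path segments that some return linkage avoids it. In Section~\ref{sec:wall} we turn such a \emph{closed} chain into a wall by moving pebbles on a graph.

The notion of a clock, its construction from common geodesics (after B\'erczi and Kobayashi \cite{BK}), and the plan of turning a dense pair of linkages into a chain come from \cite{CILNS}. We prove the versions that we need and use no result of that paper. Other borrowed ideas are credited where they occur.

\section{Preliminaries}\label{sec:prelim}

Digraphs are finite. Paths, walks and cycles are directed, a path may be a single vertex, and disjoint means vertex-disjoint. Logarithms are binary.

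Throughout the proof, $k$ is a sufficiently large integer. We write $\tO(x)$ for a quantity that is at most $x(\log k)^{c}$, and $\tOm(x)$ for one that is at least $x(\log k)^{-c}$, where $c$ is an absolute constant. All parameters that we choose are at most $k^{60}$, so their logarithms are $O(\log k)$.

\subsection{Background}
A \emph{linkage} is a set of disjoint paths, and its \emph{order} is their number. In an \emph{$A$--$B$ linkage} all paths start in $A$ and end in $B$. The set $A$ is \emph{well-linked to} $B$ if for all $A'\subseteq A$ and $B'\subseteq B$ with $|A'|=|B'|$ there is an $A'$--$B'$ linkage of order $|A'|$. A set is \emph{well-linked} if it is well-linked to itself.

In a family of walks with positive weights, the \emph{load} of a vertex is the total weight of the walks containing it. If no weights are specified, they are $1$. Menger's theorem gives the following.

\begin{lemma}\label{lem:menger}
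If a family of walks from $A$ to $B$ has total weight $x$ and all loads are at most $c$, then its union contains an $A$--$B$ linkage of order at least $x/c$.
\end{lemma}

We use the Lov\'asz Local Lemma in its asymmetric form (see \cite{MR}).

\begin{lemma}\label{lem:lll}
Consider finitely many events, each determined by some members of a family of independent random variables. Suppose that for each event, the probabilities of the events sharing a variable with it, itself included, sum to at most $1/4$. Then with positive probability no event occurs.
\end{lemma}

\subsection{Flows, minimal flows and clocks}
A \emph{flow} is a family of paths with positive weights, and its \emph{value} is the total weight. Two flows have \emph{the same ends} if, at every vertex, the same weight starts in both and the same weight ends in both. Given costs on the edges, the \emph{cost} of a flow is the weighted sum of the costs of its paths.

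\begin{lemma}\label{lem:potential}
Let $G$ be a digraph with edge costs $\gamma\ge0$. Suppose that the flows $f_1,\dots,f_c$ have minimum total cost subject to their ends and to the condition that the total load of every vertex is at most $c$. Then there are functions $y\ge0$ and $\pi_1,\dots,\pi_c$ on $V(G)$ such that
\[
 \pi_i(v)-\pi_i(u)\le\gamma(uv)+y(u)\qquad\text{for all $i$ and all edges $uv$,}
\]
with equality if $f_i$ uses $uv$. Furthermore, $y(u)>0$ only if $u$ has total load $c$.
\end{lemma}
\begin{proof}
Take the linear program with a variable for each pair of a flow and an edge, the conservation constraints, and the load constraints. Here the load of $u$ is written as the amount leaving $u$ plus the prescribed amount ending at $u$. Every feasible solution decomposes into paths and cycles, and the cycles can be dropped. Hence $f_1,\dots,f_c$ give an optimal solution. Let $\pi_i$ and $y$ be optimal dual variables for the two kinds of constraints. The assertions are dual feasibility and complementary slackness.
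\end{proof}

Let $F\subseteq G$. Give cost $0$ to the edges of $F$ and cost $1$ to all others. A flow is \emph{$F$-minimal} if its loads are at most $1$ and it has minimum cost among all such flows with the same ends. This is a fractional analogue of the minimal linkages of \cite{KK}.

\begin{lemma}\label{lem:minimal}
Let $f$ be an $F$-minimal flow of value $r$. There is a function $\pi$ on $V(G)$ with the following properties.
\begin{enumerate}
\item Along the paths of $f$, the function $\pi$ does not decrease, and it increases on every edge outside $F$.
\item For every real $x$, the \emph{cut} $X=\{v:\pi(v)\le x\}$ has a \emph{guard}, that is, a set of at most $r$ vertices containing the tail of every edge of $F$ that leaves $X$.
\end{enumerate}
\end{lemma}
\begin{proof}
Lemma~\ref{lem:potential} with $c=1$ gives (1). The set $Z=\{u\in X:\pi(u)+y(u)>x\}$ contains the tails of the edges of $F$ leaving $X$. Every $u\in Z$ has load $1$, and $u$ is the last vertex in $X$ of each path of $f$ through it. Hence $|Z|\le r$.
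\end{proof}

\begin{definition}[clock]
A \emph{clock} for two linkages $\PPP,\QQQ$ is a pair of real functions $\tau_1,\tau_2$ on their vertices such that, in the lexicographic order, $(\tau_1,\tau_2)$ does not decrease along the paths of $\PPP$ and $(-\tau_1,\tau_2)$ does not decrease along the paths of $\QQQ$. The non-empty fibres of $(\tau_1,\tau_2)$ are the \emph{ticks}. They carry two linear orders, the \emph{$\PPP$-order} given by $(\tau_1,\tau_2)$ and the \emph{$\QQQ$-order} given by $(-\tau_1,\tau_2)$. A \emph{window} is a union of ticks that form an interval in both orders.
\end{definition}

The definition is symmetric in $\PPP$ and $\QQQ$. A path of either linkage that meets a window does so in a subpath.

\begin{lemma}\label{lem:split}
Let the ticks have non-negative weights. Every window $U$ can be partitioned into at most five windows, each of which is a tick or has at most half the weight of $U$.
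\end{lemma}
\begin{proof}
Let $(a,b)$ be the value of a median tick of $U$ in the $\PPP$-order. Partition $U$ according to whether $\tau_1<a$, $\tau_1=a$ or $\tau_1>a$. Partition the middle part according to whether $\tau_2<b$, $\tau_2=b$ or $\tau_2>b$.
\end{proof}

\begin{lemma}\label{lem:geodesic}
For $1\le i\le c$, let $G$ contain an $A_i$--$B_i$ linkage of order $|A_i|=|B_i|$. Then for each $i$ there are $c$ (possibly empty) $A_i$--$B_i$ linkages whose paths together start exactly once at each vertex of $A_i$ and end exactly once at each vertex of $B_i$, such that any two of these $c^2$ linkages have a clock whose ticks are single vertices.
\end{lemma}
\begin{proof}
Give all edges cost $1$, and take optimal flows $f_1,\dots,f_c$ as in Lemma~\ref{lem:potential} with the ends of the given linkages. Let $G_i$ be the union of the paths of $f_i$. On every edge of $G_i$, the function $\pi_i$ increases by at least $1$, and $\pi_i-\pi_j$ does not decrease for any $j$. Thus $G_i$ is acyclic, and $(\pi_i-\pi_j,\pi_i)$ is a clock for every linkage in $G_i$ and every linkage in $G_j$. It remains a clock after a small perturbation that makes its second function injective.

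By integrality of network flows, $G_i$ contains $|A_i|$ paths with the ends of $f_i$ and loads at most $c$. Form a bipartite multigraph with vertices $v^-,v^+$ for $v\in V(G_i)$. Add an edge $u^+v^-$ for each use of an edge $uv$ by these paths, a pendant edge at $a^-$ for each $a\in A_i$, and a pendant edge at $b^+$ for each $b\in B_i$. Now $v^-$ and $v^+$ have equal degree, and we raise it to $c$ by dummy edges $v^+v^-$. By K\H onig's theorem there is a proper edge-colouring with $c$ colours. The non-dummy edges of each colour form an $A_i$--$B_i$ linkage in $G_i$.
\end{proof}

\section{Directed Tree-Width, Walls and Chains}\label{sec:dtw}

For the definition of directed tree-width see \cite[Definition 3.1]{KK}. We need only one fact about it. A \emph{bramble} is a set of pairwise intersecting strongly connected subgraphs, and its \emph{order} is the least size of a vertex set meeting them all. There is a constant $c$ such that directed tree-width at least $cN$ forces a bramble of order at least $N$ (see \cite[Lemma 3.6]{KK}). This has a well-known consequence.

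\begin{lemma}\label{lem:well-linked}
A digraph of directed tree-width at least $cN$ has a well-linked set of size $N$.
\end{lemma}
\begin{proof}
Let $T$ be a smallest set meeting all elements of a bramble of order at least $N$. Let $X,Y\subseteq T$ and $Z$ satisfy $|Z|<|X|=|Y|$. Some element avoids $(T\setminus X)\cup Z$ and therefore meets $X$. Likewise some element avoids $Z$ and meets $Y$. Their union contains a path from $X$ to $Y$ avoiding $Z$. By Menger's theorem, $T$ and all its subsets are well-linked.
\end{proof}

\begin{definition}[cylindrical grid and wall]
The \emph{cylindrical grid} of order $k$ has vertices $(i,j)$ for $1\le i\le k$ and $j\in\mathbb Z_{2k}$. Its edges are $(i,j)\to(i,j+1)$ and, for $i<k$, $(i,j)\to(i+1,j)$ if $j$ is odd and $(i+1,j)\to(i,j)$ if $j$ is even. Let $H$ arise from it by splitting each vertex of degree four into an edge, whose tail receives the incoming edges and whose head receives the outgoing edges. A \emph{cylindrical wall} of order $k$, or just a \emph{wall}, is a subdivision of $H$.
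\end{definition}

A wall has the cylindrical grid as a butterfly minor. We call a digraph \emph{wall-free} if no subgraph is a wall. All vertices of $H$ have degree three, so subdivisions of wall-free digraphs are wall-free. As walls contain walls of every smaller order, Theorem~\ref{thm:main} reduces to the next statement, for large $k$.

\begin{theorem}\label{thm:main-wl}
There is $N=\tO(k^{55})$ such that every digraph with a well-linked set of size $N$ contains a wall.
\end{theorem}

Let $H^*$ arise from $H$ by replacing each edge with a path of three edges. It has $O(k^2)$ vertices and maximum degree three. The following device is a directed form of the almost-embeddings used for undirected graphs, for instance in \cite{KL}.

\begin{lemma}\label{lem:almost}
Let $\varphi\colon V(H^*)\to V(G)$. For each edge $e=xy$ of $H^*$, let $Y_e$ be a walk from $\varphi(x)$ to $\varphi(y)$. If $Y_e$ and $Y_f$ are disjoint whenever $e$ and $f$ have no common end, then $G$ contains a wall.
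\end{lemma}
\begin{proof}
For $u\in V(H)$ let $D_u$ be the union of the walks of the three edges of $H^*$ at $u$. These subgraphs are disjoint. If the edge $e$ of $H$ was replaced by $e_1,e_2,e_3$, choose a path $C_e$ in $Y_{e_2}$ from $Y_{e_1}$ to $Y_{e_3}$ that is internally disjoint from both. The paths $C_e$ are disjoint, and are internally disjoint from all $D_u$.

Suppose $u$ has one incoming edge $e$ and two outgoing edges $f,g$ in $H$; the other case is symmetric. Then $D_u$ contains paths from the end of $C_e$ to the starts of $C_f$ and of $C_g$. Keep the first path, and keep the second from its last vertex on the first. These parts and the paths $C_e$ form a subdivision of $H$.
\end{proof}

\begin{definition}[chain]
A \emph{chain} of \emph{width} $w$ and \emph{length} $\ell$ consists of disjoint subgraphs $S_1,\dots,S_\ell$, the \emph{clusters}, and sets $A_i,B_i\subseteq V(S_i)$ of size $w$ such that $A_i$ is well-linked to $B_i$ in $S_i$. In addition, for each $i<\ell$ it has a perfect matching of edges from $B_i$ to $A_{i+1}$, called \emph{junction $i$}. The chain is
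\begin{enumerate}
\item \emph{returning} if the ambient digraph has a $B_\ell$--$A_1$ linkage of order at least $w/6$;
\item \emph{closed} if there is a $B_\ell$--$A_1$ linkage of order $w$ that is internally disjoint from the clusters;
\item \emph{robust} if each $S_i$ contains disjoint \emph{stubs}, one vertex set containing $x$ for each $x\in A_i\cup B_i$, with the following property: if $|Z|<w$ and $Z$ avoids the stubs of $a\in A_i$ and $b\in B_i$, then $S_i-Z$ has a path from $a$ to $b$.
\end{enumerate}
\end{definition}

By Menger's theorem, the property in (3) already implies that $A_i$ is well-linked to $B_i$. We can lower the width of a chain by keeping equally many vertices of $A_1$, vertices of $B_\ell$ and edges of each junction, chosen arbitrarily.

\section{Getting a Chain}\label{sec:chain}

The aim of this section is the following theorem.

\begin{theorem}\label{thm:chain}
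Let $W\le k^{47}$ and $3\le\Lambda=\tO(1)$. There is $N=\tO(Wk^9)$ such that every wall-free digraph with a well-linked set of size $N$ has a subdivision containing a robust returning chain of width $W$ and length $\Lambda$.
\end{theorem}

The lemmas of the first two subsections are used again in Section~\ref{sec:closed}.

\subsection{Linkages that seldom meet}
Let $N$ be even, and let $T_0,\dots,T_L$ be vertex sets of size $N$, not necessarily distinct. Given a bisection of $T_{t-1}$, a \emph{layer} for it is a family of $2N$ paths from $T_{t-1}$ to $T_t$ such that two paths start at each vertex of $T_{t-1}$, and one path from each half ends at each vertex of $T_t$.

Given a layer for every $t$, the \emph{random route} from $a\in T_0$ follows in each layer one of the two available paths, chosen uniformly. The layers are \emph{mixing} if, for all $a\in T_0$ and $b\in T_L$, this route ends at $b$ with probability at least $1/(2N)$. The next lemma is a variant of the cut-matching game of Khandekar, Rao and Vazirani \cite{KRV}; see also \cite{Louis}.

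\begin{lemma}\label{lem:game}
There are $L=O(\log^2N)$ and a rule that chooses each bisection from the preceding layers, such that all $L$ layers built by this rule are mixing.
\end{lemma}
\begin{proof}
For $v\in T_t$, let $z_v\in\mathbb R^{T_0}$ have as its $a$-th coordinate the probability that the route from $a$ is at $v$ after $t$ layers, minus $1/N$. Then $\sum_v z_v=0$. The potential $\Phi=\sum_v\|z_v\|^2$ starts at $N-1$. The vectors after the next layer are $(z_a+z_b)/2$ for $N$ pairs $ab$ that cross the bisection and cover each vertex twice. So $\Phi$ drops by $\frac14\sum_{ab}\|z_a-z_b\|^2$.

Let $x_v$ be the inner product of $z_v$ with a standard Gaussian vector. The sum $\sum x_v^2$ has mean $\Phi$ and second moment at most $3\Phi^2$. By the Paley--Zygmund inequality it is at least $\Phi/2$ with probability at least $1/12$. For a suitable constant $C$, with probability more than $11/12$ all $a,b$ satisfy $(x_a-x_b)^2\le C\log N\,\|z_a-z_b\|^2$. Fix an outcome with both properties, and bisect at a median $m$ of the $x_v$. As $\sum x_v=0$, every layer satisfies
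\[
 \sum_{ab}(x_a-x_b)^2\ge2\sum_v(x_v-m)^2\ge2\sum_vx_v^2\ge\Phi .
\]
Thus $\Phi$ drops by at least $\Phi/(4C\log N)$. After $O(\log^2N)$ layers we have $\Phi\le1/(4N^2)$, which implies mixing.
\end{proof}

\begin{lemma}\label{lem:sparse}
There is a constant $c_0\in(0,1/8]$ with the following property. Take mixing layers and a set $\RRR$ of at least $N/8$ walks from $T_L$ to $T_0$ with distinct starts and distinct ends. Discard at most $c_0N$ paths of the layers in total, and call the remaining paths and the walks of $\RRR$ \emph{members}. If at most $c_0N^2/k^2$ ordered pairs of members intersect, counting equal pairs, then there is a wall.
\end{lemma}
\begin{proof}
For each $x\in V(H^*)$, choose $R_x\in\RRR$ uniformly and independently, and let $\varphi(x)$ be its end. For an edge $e=xy$, use a further independent variable to sample the random route from $\varphi(x)$, conditioned on ending at the start of $R_y$. Let $Y_e$ be this route followed by $R_y$.

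The two ends of the route take any given value with probability at most $64/N^2$. The unconditioned route from a uniform vertex has any given ends with probability at least $1/(2N^2)$, and it uses any given path with probability $1/(2N)$. Hence $Y_e$ uses any given member with probability at most $64/N$.

So $Y_e$ uses a discarded path with probability at most $64c_0$. If $e$ and $f$ have no common end, then $Y_e$ and $Y_f$ are independent, and they use intersecting members with probability at most $64^2c_0/k^2$. Each of these events depends on at most six variables. Each variable occurs in $O(1)$ events of the first kind and $O(k^2)$ of the second. For small $c_0$, Lemmas~\ref{lem:lll} and~\ref{lem:almost} give a wall.
\end{proof}

\subsection{Linkages that often meet}
A set of \emph{marks} for linkages $\PPP,\QQQ$ is a set of vertices, each lying on a path of $\PPP$ and on a path of $\QQQ$, with no two on the same pair of paths. The \emph{span} of a path containing a mark is its shortest subpath containing all its marks. A chain \emph{runs along} a linkage if $A_1$ consists of start vertices and $B_\ell$ of end vertices of that linkage.

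\begin{lemma}\label{lem:dense}
There is a constant $C$ with the following property. Let $w\ge1$, $\ell\ge3$, $0<\delta\le1$ and
\[
 \sigma=C\delta^{-1}\ell\log(\ell/\delta),\qquad p,q\ge w\delta^2\sigma^4 .
\]
Let $\PPP,\QQQ$ be linkages of order at most $p$ and $q$, respectively, with a clock and at least $\delta pq$ marks. Suppose no tick contains more than $pq/\sigma^2$ marks. Then the union of $\PPP$ and $\QQQ$ contains
\begin{enumerate}
\item a robust chain, and
\item a chain whose clusters $S_2,\dots,S_{\ell-1}$ lie in the union of at most $14w^2\ell$ spans,
\end{enumerate}
each of width $w$ and length $\ell$ and running along $\PPP$ or along $\QQQ$.
\end{lemma}

The condition on ticks always holds if they are single vertices.

\begin{proof}
Let $\kappa=C_0\log(\ell/\delta)$, $\rho=\delta/(16\kappa\ell)$ and $J=\lceil\log(2/\rho^2)\rceil$, where the constant $C_0$ is so large that $\kappa\ge4(J+1)$. Let $g=4\ell$, $u=16w$ and $s=\lfloor\rho p/(40g\kappa)\rfloor$. If $C$ is large compared with $C_0$, then
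\begin{equation}\label{eq:dense}
 \sigma^{-2}\le\rho^2/2,\qquad s\ge2u,\qquad s^2\ge2wp,\qquad s\ge\frac{320u\kappa p}{\rho q}.
\end{equation}
Let $E\le pq$ be the number of marks.

\step{Step 1. Choosing a scale.}
Start with the window of all vertices at level $0$. Apply Lemma~\ref{lem:split} repeatedly, weighting each tick by its number of marks, to get partitions at levels $1,\dots,J$. Every window at level $J$ has at most $\rho^2pq/2$ marks.

If a path has marks in a window, its \emph{segment} there is the shortest subpath containing these marks. A $\PPP$-segment is \emph{rich} if it has more than $\rho q$ marks, and a $\QQQ$-segment is \emph{rich} if it has more than $\rho p$. In a window with $m$ marks, at most $m^2/(\rho^2pq)$ marks lie on two rich segments. At level $J$ this is at most $m/2$. So for at least half of the marks there is a first level at which one of their two segments is not rich.

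By the pigeonhole principle and symmetry, there is a set $M$ of at least $E/\kappa$ marks that have the same first level $j$, and whose $\PPP$-segments at level $j$ are not rich. From now on we consider only the windows of level $j$, the marks in $M$, and the segments containing such marks. There are
\begin{equation}\label{eq:segments}
 \text{at most }\frac{5E}{\rho q}\ \PPP\text{-segments and at most }\frac{5E}{\rho p}\ \QQQ\text{-segments.}
\end{equation}
For $j=0$ this follows from $E\ge\rho pq$. For $j>0$, each segment is one of at most five that lie in a rich segment of level $j-1$.

\step{Step 2. Constructing lists.}
Consider triples $(a,b,Q)$, where the $\QQQ$-segment $Q$ has marks on the distinct $\PPP$-segments $a$ and $b$. Say that $Q$ \emph{leads from $a$ to $b$} if its mark on $a$ comes first. In that case the triple is \emph{bad} if fewer than $u$ $\QQQ$-segments lead from $a$ to $b$ and have their mark on $b$ earlier on $b$ than that of $Q$. If instead $Q$ leads from $b$ to $a$, the triple is \emph{bad} if fewer than $u$ $\QQQ$-segments lead from $b$ to $a$ and have their mark on $b$ later on $b$ than that of $Q$. Each ordered pair $(a,b)$ lies in at most $2u$ bad triples. By \eqref{eq:segments} there are at most $10upE/(\rho q)$ bad triples.

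A \emph{list} on $Q$ is a sequence of $gs$ $\PPP$-segments having marks on $Q$, in the order of these marks along $Q$, such that for each member $a$ at most $s/4$ members $b$ make $(a,b,Q)$ bad. We claim that there are lists, no two with a common member, that cover at least $|M|/(2\rho q)\ge8\ell p$ segments.

Suppose that fewer than $|M|/(2\rho q)$ segments are covered so far. Then at least $|M|/2$ marks lie on uncovered $\PPP$-segments. On each $\QQQ$-segment, divide these marks into batches of size $2gs$ and a smaller remainder. By \eqref{eq:segments} the remainders contain at most $|M|/4$ marks, so there are at least $E/(8gs\kappa)$ batches. A bad triple has both its marks in at most one batch. Hence some batch contains at most
\[
 \frac{80gsu\kappa p}{\rho q}\le\frac{gs^2}{4}
\]
bad triples. At most $gs$ of its $\PPP$-segments are the first entry of more than $s/4$ of these triples. Any $gs$ of the others form a new list. This proves the claim.

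\step{Step 3. Joining lists.}
Divide each list into $g$ consecutive \emph{cells} of size $s$. We identify a cell with the set of paths of $\PPP$ containing its segments. A \emph{thread} is a sequence of lists whose windows strictly increase in the $\PPP$-order, together with an \emph{entry cell} and an \emph{exit cell} in each list, such that
\begin{itemize}
\item in each list, the exit cell comes at least two places after the entry cell, and
\item each exit cell shares at least $w$ paths with the next entry cell.
\end{itemize}
We show that there is a thread of $\ell$ lists. Suppose not. The \emph{height} of a cell is the greatest length of a thread having it as last exit cell, or $0$ if there is none. Heights lie in $\{0,\dots,\ell-1\}$ and do not decrease along a list. A cell is \emph{flat} if the cell two places later exists and has the same height. At most $2\ell$ cells of a list are not flat, so at least half of all cells are flat.

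Two flat cells of equal height share fewer than $w$ paths. Indeed, cells in the same window are disjoint. If the windows differ and $w$ paths are shared, we can extend a longest thread ending at the earlier cell (the empty thread for height $0$), by entering at the later cell and leaving two places further on. This contradicts the flatness of the later cell.

If there are $x$ flat cells of some height, the Cauchy--Schwarz inequality therefore gives $(xs)^2/p\le xs+x^2w$. As $s^2\ge2wp$, we get $x\le2p/s$. So the lists cover at most $4\ell p$ segments, contrary to Step 2.

\step{Step 4. Constructing the chains.}
Take a thread with windows $U_1,\dots,U_\ell$. For $1\le i<\ell$, let $\XXX_i$ consist of $w$ paths common to the $i$-th exit cell and the next entry cell. Let $\XXX_0$ and $\XXX_\ell$ consist of $w$ paths of the first entry cell and of the last exit cell, respectively.

On each path of $\XXX_{i-1}$, the \emph{entry stub} of $S_i$ runs from the first vertex in $U_i$ to the end of the segment in $U_i$. On each path of $\XXX_i$, the \emph{exit stub} runs from the start of the segment in $U_i$ to the last vertex before $U_{i+1}$. For $i=1$ the entry stubs start instead at the starts of their paths, and for $i=\ell$ the exit stubs end at the ends of their paths. Let $A_i$ consist of the starts of the entry stubs and $B_i$ of the ends of the exit stubs. Let $S_i$ be the union of these $2w$ disjoint stubs and all segments in $U_i$. The clusters lie in disjoint intervals of the $\PPP$-order, and $\XXX_i$ supplies junction $i$.

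Let $a$ be a segment of the $i$-th entry cell and $c$ a segment of the $i$-th exit cell, and let their list lie on $Q$. In a cell between the two, at least $s/2\ge u$ segments $b$ make neither $(a,b,Q)$ nor $(c,b,Q)$ bad. For each such $b$ there are $u$ choices of a $\QQQ$-segment $Q'$, and independently $u$ choices of a $\QQQ$-segment $Q''$, such that one can walk from the start of $a$ to the end of $c$ along $a,Q',b,Q'',c$. Call $(Q',b,Q'')$ a \emph{connection}. A set of fewer than $w$ vertices avoids some connection. This proves (1).

For (2), keep only the stubs and four connections for each pair of an entry stub and an exit stub. Choose them greedily so that two connections belonging to a common stub use no common segment. This is possible because fewer than $8w$ other connections matter at each choice. Each cluster now uses at most $14w^2$ paths, and for $1<i<\ell$ it lies within their spans.

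It remains to check well-linkedness. Let $A'\subseteq A_i$ and $B'\subseteq B_i$ have size $x$, and let $|Z|<x$. Then $Z$ avoids the stubs of more than $x/2$ vertices in one of these sets, and the stub of some vertex in the other. More than $2x$ connections join the latter stub to the former ones. A vertex lies on at most one $\PPP$-segment and one $\QQQ$-segment, hence on at most two of these connections. So $Z$ does not separate $A'$ from $B'$.
\end{proof}

\subsection{Constructing gates}
Lemma~\ref{lem:sparse} yields two linkages that often meet, but it gives no clock for them. We use these linkages to construct short paths, called gates, that can serve as the vertices of $H^*$. The linkages between the gates can then be rerouted by Lemma~\ref{lem:geodesic}.

\begin{proof}[Proof of Theorem~\ref{thm:chain}]
Choose constants $c_1,c_2,c_3$ sufficiently large, in this order, and set
\begin{gather*}
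 p=\lceil Wk^6(\log k)^{c_1}\rceil,\qquad q=\lceil pk^2(\log k)^{c_2}\rceil,\qquad N=2\lceil pk^3(\log k)^{c_3}\rceil,\\
 \mu=p/\log^2k,\qquad \delta=1/(k^2\log^3k).
\end{gather*}
Let $G$ be wall-free with a well-linked set $T$ of size $N$. Suppose that no subdivision of $G$ contains the required chain.

\step{Step 1. Many paths of equal rank.}
Apply Lemma~\ref{lem:game} with $T_t=T$ for all $t$. Form each layer from four linkages, one from each half of the bisection to each half. Let $\RRR$ consist of the one-vertex paths in $T$. These are $O(\log^2k)$ linkages in all. By Lemma~\ref{lem:sparse}, two of them have $\tOm(N^2/k^2)$ intersecting pairs of paths.

The \emph{rank} of a path $Z$ is the maximum order of a $T$--$T$ linkage all of whose paths meet $Z$. Adding a vertex to $Z$ raises its rank by at most one. Cut each path of one of our two linkages greedily into disjoint subpaths of rank $2p$ and a remainder of smaller rank. Each part meets at most $2p$ paths of the other linkage. We obtain a linkage $\ZZZ$ of paths of rank $2p$ with
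\[
 |\ZZZ|\ge\tOm\bigl(N^2/(pk^2)\bigr)-N\ge4q\,|V(H^*)| .
\]

\step{Step 2. Two flows for each path.}
Let $Z\in\ZZZ$, and choose a set $J\subseteq V(Z)$ of $2p$ vertices on distinct paths of a $T$--$T$ linkage. There is a flow with loads at most $1$ in which weight $1/2$ starts at each vertex of $J$ and weight $p/N$ ends at each vertex of $T$. To see this, follow the linkage from $J$ to $T$ with weight $1/2$, and continue with the average of linkages to all subsets of $T$ of size $2p$.

Let $f_Z^+$ be a $\bigcup\ZZZ$-minimal flow with these ends. Define $f_Z^-$, from $T$ to $J$, symmetrically. Both flows have value $p$. By integrality of the flow polytope, and dropping cycles, we may choose the paths of each flow so that it is a convex combination of linkages of order $p$. A subpath of a path of $\ZZZ$ is \emph{heavy} for one of these flows if it meets paths of that flow of total weight at least $\delta p$.

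\begin{claim}\label{cl:heavy}
None of the flows $f_Z^\pm$ has $q$ disjoint heavy subpaths.
\end{claim}
\begin{proof}
Otherwise some linkage $\PPP$ of the convex combination has at least $\delta pq$ intersecting pairs with $q$ disjoint subpaths. Sort the subpaths by the number of paths of $\PPP$ that they meet. Comparison with the harmonic series gives $q'\le q$ subpaths, each meeting at least $3d$ paths of $\PPP$, where $d$ is an integer and $q'd=\Omega(\delta pq/\log k)$. In particular $d=\tOm(p/k^2)\ge W$. By the choice of $c_2$, the ratio $q'd/p^2$ is as large a power of $\log k$ as we need, and so $q'\ge p$.

On each of these subpaths choose $3d$ vertices on distinct paths of $\PPP$, and mark the middle $d$. Let $\QQQ$ be the set of the spans of the subpaths. Put $\varepsilon=d/(2p)$, and let $\sigma=\tO(p/d)$ be the number in Lemma~\ref{lem:dense} for density $\varepsilon$ and length $\Lambda$. We have $p,q'\ge W\varepsilon^2\sigma^4$, since the right side is $\tO(Wk^4)$.

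Let $\pi$ be given by Lemma~\ref{lem:minimal} for our flow. A path of $\PPP$ that has a mark in a fibre of $\pi$ meets this fibre in a subpath of a path of $\ZZZ$. It contains none of our $q'$ subpaths entirely, as they also meet other paths of $\PPP$. So it has at most two marks in the fibre, and the fibre has at most $2p\le pq'/(2\sigma^2)$ marks.

Group consecutive fibres greedily into classes with at most $pq'/\sigma^2$ marks. This takes at most $2d\sigma^2/p=\tO(p/d)$ cuts. Their guards have $\tO(p^2/d)\le q'/2$ vertices in total. Delete from $\QQQ$ all paths containing such a vertex, together with their marks. The index of the class does not decrease along $\PPP$ and does not increase along the remaining paths of $\QQQ$. With a constant second function it is therefore a clock. At least $\varepsilon pq'$ marks remain, so Lemma~\ref{lem:dense} gives a robust chain of width $W$ and length $\Lambda$.

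Any $W$ end vertices of $\PPP$ can be joined to any $W$ start vertices of $\PPP$ by $W$ walks with loads at most $2$, using the linkage through $J$ and the well-linkedness of $T$. So the chain is returning if it runs along $\PPP$. Suppose it runs along $\QQQ$. From each vertex of $B_\Lambda$, continue along its subpath to one of the last $d$ chosen vertices, and from there along $\PPP$ to an end vertex. As $d\ge W$, we can use distinct paths of $\PPP$. Reach $A_1$ from start vertices of $\PPP$ in the symmetric way. Altogether we get $W$ walks from $B_\Lambda$ to $A_1$ with loads at most $6$. By Lemma~\ref{lem:menger} the chain is again returning, a contradiction.
\end{proof}

\step{Step 3. Gates.}
Concatenate $f_Z^-$ and $f_Z^+$ at the vertices of $J$, splitting weights as necessary. We call the result the \emph{walks of $Z$}. They have total weight $p$ and loads at most $2$, and all of them meet $Z$. A \emph{gate} of $Z$ is a subpath $Z'$, divided into an initial part $Z^-$ and the remaining part $Z^+$, such that walks of weight at least $\mu$ first visit $Z'$ in $Z^-$, and walks of weight at least $\mu$ last visit $Z'$ in $Z^+$.

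\begin{claim}
Every $Z\in\ZZZ$ has a gate.
\end{claim}
\begin{proof}
Suppose not. Let $Z'$ be a subpath met by walks of weight $m\ge p/2$. Let $Z^-$ be its shortest initial part containing first visits of weight at least $\mu$, and let $Z^+$ be the rest. The first visits in $Z^-$ have weight less than $\mu+2$. The last visits in $Z^+$ have weight less than $\mu$, since $Z'$ is not a gate. So each of the two parts is met by walks of weight at least $m-\mu-2$.

Start with $Z$ and split all parts in this way for $\lceil\log(2q)\rceil$ rounds. As $(\mu+2)\lceil\log(2q)\rceil\le p/2$, we obtain $2q$ disjoint subpaths, each met by walks of weight at least $p/2$. Each is heavy for $f_Z^-$ or $f_Z^+$, contrary to Claim~\ref{cl:heavy}.
\end{proof}

\step{Step 4. Linking the gates.}
Join two distinct paths of $\ZZZ$ if one is heavy for a flow of the other. By Claim~\ref{cl:heavy}, this graph has an orientation with all out-degrees less than $2q$, so it is $4q$-colourable. Choose distinct, pairwise non-adjacent paths $Z_x$ for $x\in V(H^*)$, with gates $Z_x^-Z_x^+$. Delete those walks of $Z_x$ that meet another chosen path. Their weight is at most $2\delta p|V(H^*)|\le\mu/2$.

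Let $e=xy$ be an edge of $H^*$. The remaining walks of $Z_x$ that last visit its gate in $Z_x^+$ have weight at least $\mu/2$, and at most $p/N$ of it ends at any vertex. Hence there are at least $\mu N/(4p)$ vertices of $T$ at each of which such walks of weight at least $\mu/(4N)$ end. The same holds for the starts of the remaining walks of $Z_y$ that first visit its gate in $Z_y^-$. Join these two subsets of $T$ by a linkage of order at least $\mu N/(4p)$. By the definition of rank, at most $2p|V(H^*)|$ of its paths meet a chosen path, and this is less than half of them.

Send weight $\mu/(4N)$ along each of the other paths, preceded by the above walks of $Z_x$ and followed by those of $Z_y$. We obtain walks of total weight $\tOm(p)$, each of which has three parts: from $T$ to $Z_x^+$, from $Z_x^+$ to $Z_y^-$ with no inner vertex on a chosen gate, and from $Z_y^-$ to $T$. Place the three parts in three disjoint copies of $G$, joined by edges between corresponding vertices. The loads are at most $5$. Lemma~\ref{lem:menger}, applied to this auxiliary digraph, yields a $Z_x^+$--$Z_y^-$ linkage $\mathcal L_e$ of order $\tOm(p)$ in $G$ that is internally disjoint from the chosen gates. It also yields a linkage from $T$ onto the starts of $\mathcal L_e$, and a linkage from all its ends to $T$.

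\step{Step 5. Rerouting.}
After subdividing edges, we may assume that all paths of all $\mathcal L_e$ have inner vertices. Delete the chosen gates, and apply Lemma~\ref{lem:geodesic} to what remains of the $O(k^2)$ linkages $\mathcal L_e$. For each $e$, take the largest of the resulting linkages, and trim these to linkages $\PPP_e$ of a common order $p'=\tOm(p/k^2)$.

Suppose that we can choose one path from each $\PPP_e$ so that these paths are disjoint. Let $\varphi(x)$ be the first vertex of $Z_x^+$, and extend the path chosen for $e=xy$ through the gates of $x$ and $y$ to a walk from $\varphi(x)$ to $\varphi(y)$. Then Lemma~\ref{lem:almost} gives a wall. So no such choice exists. By Lemma~\ref{lem:lll}, applied to uniform choices, two of the linkages $\PPP_e$ have $\Omega(p'^2/k^2)$ intersecting pairs.

Mark one vertex for each such pair. Lemma~\ref{lem:dense} requires order $\tO(Wk^4)$, which $p'$ exceeds by the choice of $c_1$. We get a robust chain of width $W$ and length $\Lambda$ along some $\PPP_e$. The last and first edges of $\mathcal L_e$, the two further linkages from Step 4 and a $T$--$T$ linkage give $W$ walks from $B_\Lambda$ to $A_1$ with loads at most $5$. So this chain is returning, which is the final contradiction.
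\end{proof}

\section{From Chains to Closed Chains}\label{sec:closed}

The linkage back to the start of a returning chain may meet the clusters anywhere. In this section we construct a new chain whose return linkage avoids it.

\begin{theorem}\label{thm:closed}
Let $w=O(k^2)$ and $\ell=O(k^6)$. There are $W=\tO(k^{46})$ and $\Lambda=O(\log^4k)$ such that every wall-free digraph with a robust returning chain of width $W$ and length $\Lambda$ has a subdivision containing a closed chain of width $w$ and length $\ell$.
\end{theorem}

\subsection{Ordering the return linkage}
We first arrange that the return linkage passes through the chain in reverse order. This corresponds to the taming of jumps in \cite[Section 6]{KK}.

\begin{definition}[fold]
A \emph{fold} of \emph{order} $N$ and \emph{length} $L$ in $G$ consists of disjoint vertex sets $V_0,\dots,V_{L+1}$ and linkages $\PPP,\RRR$ of order $N$ such that the following hold.
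\begin{enumerate}
\item Each path of $\PPP$ consists of non-empty subpaths in $V_0,\dots,V_{L+1}$, in this order, and the edges between them. The same holds for $\RRR$ in the reverse order.
\item The end vertices of each of the two linkages are the start vertices of the other.
\item For every $t$, the set $P_t^-$ of first vertices of the subpaths of $\PPP$ in $V_t$ is well-linked in $G[V_t]$ to the set $P_t^+$ of their last vertices.
\end{enumerate}
We define $R_t^-$ and $R_t^+$ in the same way from $\RRR$.
\end{definition}

\begin{lemma}\label{lem:fold}
Let $N,L\ge1$. If $G$ has a robust returning chain of width $W=100(L+1)N$ and length $\Lambda=(L+2)(2L+9)$, then a subdivision of $G$ has a fold of order $N$ and length $L$.
\end{lemma}
\begin{proof}
We may allow paths of $\RRR$ to skip some of $V_1,\dots,V_L$, since subdividing edges repairs this.

Let $F$ be the union of the clusters and junctions, and let $r=6N$. Give weight $1/2$ to each of $2r$ disjoint paths from $B_\Lambda$ to $A_1$. Extend them backwards through $S_\Lambda$ and forwards through $S_1$, averaging over all subsets of size $2r$ of $A_\Lambda$ and of $B_1$. This yields a flow with loads at most $1$ in which weight $r/W$ starts at each vertex of $A_\Lambda$ and ends at each vertex of $B_1$. Let $f$ be an $F$-minimal flow with these ends. We use the cuts and guards of Lemma~\ref{lem:minimal}.

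An edge of a junction is \emph{clear of} a set $Z$ if the stubs of both its ends avoid $Z$. At most $|Z|$ edges of each junction are not clear of $Z$. For a cut $X$, let $\theta(X)$ be the least $i$ such that more than $r$ edges of junction $i$ meet $X$, or $\Lambda$ if there is no such $i$. Then $\theta$ does not increase as $X$ grows, $\theta(\emptyset)=\Lambda$, and $\theta(V(G))=1$.

Let $Z$ be the guard of $X$. No path of $F-Z$ leaves $X$. If $\theta(X)<\Lambda$, some edge of junction $\theta(X)$ is clear of $Z$ and meets $X$. By robustness, every edge of a later junction that is clear of $Z$ therefore has both ends in $X$.

Suppose that we have selected at most $L+1$ cuts, and let $Z^*$ be the union of their guards. An edge of junction $i$ is \emph{typical} if it is clear of $Z^*$ and disjoint from every selected cut $X$ with $i<\theta(X)$. At most $2(L+1)r\le W/8$ edges of a junction are not typical. For $1<i<\Lambda$, robustness shows that the heads of any $N$ typical edges of junction $i-1$ are well-linked in $S_i-Z^*$ to the tails of any $N$ typical edges of junction $i$. Moreover, let each of $X\subseteq X'$ be a selected cut, $\emptyset$ or $V(G)$. If
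\begin{equation}\label{eq:interior}
 \theta(X')+2\le i<\theta(X),
\end{equation}
then these linkages lie in $X'\setminus X$, because they start in $X'$, end outside $X$, and leave neither set.

\step{Case 1. The values of $\theta$ on consecutive cuts always differ by at most $2L+7$.}
Choose cuts $V(G)=X_0\supset X_1\supset\dots\supset X_{L+2}=\emptyset$ greedily with $\theta(X_{t+1})\ge\theta(X_t)+3$ for all $t$. Select $X_1,\dots,X_{L+1}$, and let $V_t=X_t\setminus X_{t+1}$. The paths of $f$ that start and end at typical edges have weight at least $3r/4$. Let $\RRR$ be a linkage of order $N$ obtained from them by Lemma~\ref{lem:menger}. It starts in $V_{L+1}$, ends in $V_0$, and never enters a cut.

Let $\PPP$ be a linkage in $F-Z^*$ from the ends of $\RRR$ to the starts of $\RRR$ that uses typical edges in every junction. It never leaves a selected cut. By \eqref{eq:interior}, it can be rerouted freely in some cluster inside each $V_t$. So we have a fold.

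\step{Case 2. Two consecutive cuts $X\subset X'$ satisfy $\theta(X)-\theta(X')>2L+7$.}
Select $X$ and $X'$, and let $U=X'\setminus X$. Choose $c$ such that all $i$ with $c-L-1\le i\le c+L+4$ satisfy \eqref{eq:interior}. Let
\[
 I^-=\{c-L-1,\dots,c\},\qquad I^+=\{c+2,\dots,c+L+3\},
\]
and let $U^\pm$ be the set of vertices of $U$ in the clusters with index in $I^\pm$.

As $U$ is a fibre of $\pi$, a path of $f$ that meets $U$ does so in a path of $F$. If it meets both $U^-$ and $U^+$, it therefore reaches $B_c$ before it meets $U^+$. Otherwise it avoids one of the two sets. One of these three types of paths has weight at least $2N$. Hence there is a linkage of order $2N$ that goes from $A_\Lambda$ to $B_1$ and avoids $U^-$, or from $A_\Lambda$ to $B_1$ and avoids $U^+$, or from $A_\Lambda$ to $B_c$ and avoids $U^+$. Let $U^*$ be the avoided set and $I$ its interval of indices.

Extend this linkage backwards, through the clusters after $I$, to heads of typical edges of the junction after $I$. Extend it forwards, through clusters before $I$, to tails of typical edges of the junction before $I$. At least one whole cluster is available for each extension. The loads are at most $2$, so we get a linkage $\mathcal L$ of order $N$ from such heads to such tails that avoids $U^*$.

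Let $\RRR$ consist of the $N$ typical edges that leave the ends of $\mathcal L$. Let $\PPP$ start at their heads, pass through the clusters of $I$ in $F-Z^*$ by typical edges, and continue along $\mathcal L$. Let $V_0,\dots,V_{L+1}$ be the sets $V(S_i)\cap U$ for $i\in I$, with the vertices of $\mathcal L$ added to the last one. This is a fold.
\end{proof}

\subsection{Avoiding a thin chain}

\begin{proof}[Proof of Theorem~\ref{thm:closed}]
We may assume $w\ge k^2$. Let $N=2\lceil k^{46}(\log k)^{c}\rceil$ for a large constant $c$. Let $L=O(\log^2k)$ be as in Lemma~\ref{lem:game}, and let $W,\Lambda$ be as in Lemma~\ref{lem:fold}. Set
\[
 b=14(2w)^2(\ell+2)=O(k^{10}),\qquad \eta=\frac{c_0}{10^4L},\qquad \Delta=\lfloor\eta N/b\rfloor .
\]
By Lemma~\ref{lem:fold}, we may assume that the wall-free digraph $G$ has a fold of order $N$ and length $L$. Suppose that it has no closed chain of width $w$ and length $\ell$.

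Let $1\le t\le L$. Any $x$ vertices of $P_t^+$ can be joined to any $x$ vertices of $R_t^-$ by $x$ walks with distinct starts, distinct ends, loads at most $2$, and inner vertices in $V_{t+1}\cup\dots\cup V_{L+1}$. For this, follow $\PPP$, suitably rerouted in $V_{t+1}$, and come back along $\RRR$. In the same way, $R_t^+$ can be joined to $P_t^-$ through $V_0\cup\dots\cup V_{t-1}$. We call these families of walks \emph{turns}.

We play the game of Lemma~\ref{lem:game} with $T_t=P_{t+1}^-$. In round $t$ we are given a bisection of $P_t^-$, and we bisect $P_t^+$ arbitrarily. Apply Lemma~\ref{lem:geodesic} in $G[V_t]$ to five pairs of sets: the four pairs consisting of a half of $P_t^-$ and a half of $P_t^+$, and the pair $(R_t^-,R_t^+)$. We obtain $20$ \emph{forward} linkages with $2N$ paths in total, and $5$ \emph{backward} linkages with $N$ paths in total. The forward paths, each extended by the next edge of $\PPP$, form layer $t$.

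Fix $t$ for the next two claims.

\begin{claim}\label{cl:light}
Let $\XXX,\YYY$ be two of the $25$ linkages. There is no set of at least $\eta\Delta N/2$ marks for them with the following property: for each of $\XXX$ and $\YYY$, some linkage of the opposite direction has a subset of at least $2\eta N$ paths, of which every span in $\XXX$ or $\YYY$ meets at most $\Delta$.
\end{claim}
\begin{proof}
Otherwise apply Lemma~\ref{lem:dense}(2) with $p=q=N$, width $2w$, length $\ell+2$ and $\delta=\eta\Delta/(2N)=\tOm(k^{-10})$. The lemma requires order $\tO(w\ell^4\delta^{-2})=\tO(k^{46})$, which $N$ exceeds. We get a chain $S_0,\dots,S_{\ell+1}$ along, say, $\XXX$, whose inner clusters $S_1,\dots,S_\ell$ lie in $b$ spans. They meet at most $b\Delta\le\eta N$ of the given paths of the direction opposite to $\XXX$. So $2w$ of these paths avoid the inner clusters.

Now follow a linkage through $S_{\ell+1}$, a turn, these $2w$ paths, another turn, and a linkage through $S_0$. This gives $2w$ walks from $A_{\ell+1}$ to $B_0$ that avoid the inner clusters and have loads at most $2$. By Lemma~\ref{lem:menger} they contain a linkage of order $w$. Together with edges of the two outer junctions, it makes $S_1,\dots,S_\ell$ a closed chain of width $w$, a contradiction.
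\end{proof}

\begin{claim}\label{cl:opposite}
From any forward and any backward linkage one can discard at most $7\eta N$ paths in total, so that every remaining path of either linkage meets at most $\Delta$ remaining paths of the other.
\end{claim}
\begin{proof}
Let $\XXX,\YYY$ be the two linkages. For a window $U$ of their clock, let $\Gamma_U$ be the bipartite graph on $\XXX\cup\YYY$ in which two paths are adjacent if they meet in $U$. Define
\[
 \psi(U)=\min_{S\subseteq\XXX\cup\YYY}\bigl(\Delta|S|+|E(\Gamma_U-S)|\bigr).
\]
If $S$ attains the minimum, then $\Gamma_U-S$ has maximum degree at most $\Delta$, and every member of $S$ has at least $\Delta$ neighbours outside $S$. So it suffices to show that $\psi\le7\eta\Delta N$ for the window of all vertices.

Suppose not. Then both linkages have more than $7\eta N$ paths. Choose a minimal window $U$ with $\psi(U)>\eta\Delta N$. The function $\psi$ is subadditive and is at most $1$ on ticks. Lemma~\ref{lem:split} with unit weights therefore gives $\psi(U)\le5\eta\Delta N$. Let $S$ attain the minimum for $U$. Then $\XXX\setminus S$ and $\YYY\setminus S$ each have at least $2\eta N$ paths. By symmetry assume $|S\cap\YYY|\ge|S\cap\XXX|$.

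Follow each $Y\in\YYY$ through $U$. Mark its first vertex on each of the first $\Delta$ paths of $\XXX\setminus S$ that it meets there, or on all of them if there are fewer. The number of marks is
\[
 \Delta|S\cap\YYY|+|E(\Gamma_U-S)|\ge\psi(U)/2>\eta\Delta N/2 .
\]
By construction, a span in $\YYY$ meets at most $\Delta$ paths of $\XXX\setminus S$. A span in $\XXX$ lies in $U$ and belongs to a path outside $S$, so it meets at most $\Delta$ paths of $\YYY\setminus S$. Each span meets only one path of its own linkage. This contradicts Claim~\ref{cl:light}.
\end{proof}

Discard paths according to Claim~\ref{cl:opposite} for all $100$ pairs of opposite linkages in $V_t$. At most $700\eta N$ paths are lost, so in each direction some linkage keeps at least $N/10-700\eta N\ge2\eta N$ paths. By Claim~\ref{cl:light}, two linkages of the same direction now have fewer than $\eta\Delta N/2$ intersecting pairs of remaining paths. Altogether $O(\Delta N)$ pairs of remaining paths intersect in $V_t$. Over all $t$, we have discarded at most $c_0N\le N/8$ paths.

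It remains to provide the walks from $T_L$ to $T_0$. Inside $V_{L+1}$, the paths of $\PPP$ and $\RRR$ combine to $N$ walks from $P_{L+1}^-$ to $R_{L+1}^+$ with loads at most $2$. Take a linkage of order $N/2$ from them, and continue it to $R_0^-$ along backward paths and the edges of $\RRR$ between the sets $V_t$. In the same way, at least $N/4$ of these walks can be continued disjointly inside $V_0$ to $P_0^+$, and then by an edge to $T_0$. At least $N/8$ of them contain no discarded path.

Consider these walks and the remaining paths of the layers. Every vertex lies on $O(1)$ of them, so their last vertices account for $O(LN)$ intersecting pairs. The total number of intersecting pairs is thus $O(L\Delta N)=O(N^2/b)$, which is less than $c_0N^2/k^2$. By Lemma~\ref{lem:sparse}, $G$ contains a wall, a contradiction.
\end{proof}

\section{From Closed Chains to Cylindrical Walls}\label{sec:wall}

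The last stage of the proof is the following theorem.

\begin{theorem}\label{thm:wall}
There are $w=O(k^2)$ and $\ell=O(k^6)$ such that every digraph with a closed chain of width $w$ and length $\ell$ contains a wall.
\end{theorem}

We set
\[
 m=k+1,\quad n=14k^2,\quad w=12n,\quad \lambda=m^2(6n+1)+1,\quad \ell=4k^2\lambda+1,
\]
and fix a closed chain of width $w$ and length $\ell$. We reserve its last cluster. For any $X\subseteq B_{\ell-1}$ and $Y\subseteq A_1$ of equal size, this cluster and the return linkage provide a \emph{closing linkage} from $X$ onto $Y$ that is internally disjoint from the other clusters. We divide the other clusters into $4k^2$ \emph{blocks} of $\lambda$ consecutive clusters. We also fix an $A_1$--$B_{\ell-1}$ linkage of order $w$ through them, and call its paths \emph{strands}.

A \emph{rung} of a linkage is a path from one of its members to another that is otherwise disjoint from the linkage. If the members are $Y_i$, a rung from $Y_i$ to $Y_j$ has \emph{type} $(i,j)$. A sequence of rungs is \emph{successive} if the rungs are disjoint and their ends occur on each member in the order of the sequence. The \emph{wall sequence} consists of $k$ repetitions of the types
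\[
 (1,2),(2,3),\dots,(k-1,k),(k,k-1),\dots,(3,2),(2,1).
\]
Suppose that $Y_1,\dots,Y_k$ have successive rungs of these types, and that they lie on $k$ disjoint cycles, one on each, which avoid the interiors of the rungs. Then the cycles and the rungs form a wall.

\subsection{Long bare paths}
For a set of consecutive clusters, their \emph{rung graph} is the undirected graph on the strands in which two strands are adjacent if one of these clusters contains a rung between them, in either direction. It is connected, by well-linkedness. A path in this graph is \emph{bare} if its inner vertices have degree two.

Distinguishing cases by long bare paths is familiar from the undirected setting \cite{LS,CC}. The staircases and the monotone return used in the next proof come from \cite{RRST}.

\begin{lemma}\label{lem:bare}
If the rung graph of $6n$ consecutive clusters has a bare path on $2n+3$ vertices, then there is a wall.
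\end{lemma}
\begin{proof}
Let the bare path be $v_{-n-1},\dots,v_{n+1}$. In each cluster take a path from the strand $v_0$ to the strand $v_{n+1}$, and stop it when it first meets $v_{n+1}$ or $v_{-n-1}$. By symmetry, we may assume that it stops at $v_{n+1}$ in $3n$ of the clusters. Number these $1,\dots,3n$ in order. In each of them the path contains rungs from $v_x$ to $v_{x+1}$ for all $0\le x\le n$, and the rungs for values of $x$ of the same parity are disjoint.

For $1\le x,y\le n$, let $(x,y)$ denote the subpath of $v_x$ from the end of the incoming rung in cluster $x+2y-1$ to the start of the outgoing rung in cluster $x+2y$. A rung leads \emph{right} from $(x,y)$ to $(x+1,y)$, and the strand leads \emph{up} from $(x,y)$ to $(x,y+1)$. Disjoint paths and successive rungs in this acyclic $n\times n$ grid give disjoint paths and successive rungs in our digraph.

Let $q=4k^2$, and take a closing linkage from the ends of $v_{n-q+1},\dots,v_n$ to the starts of $v_1,\dots,v_q$. By the Erd\H os--Szekeres theorem, $2k$ of its paths either preserve or reverse the order of the indices. Let their indices be $x_1<\dots<x_{2k}\le q$ and $n-q<x_1'<\dots<x_{2k}'$.

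Define $Y_i$ as follows. Start at $(x_i,1)$, go up to $(x_i,2k+1-i)$, and go right to $(q+i,2k+1-i)$. Then go alternately right and up, $q$ times each. Finally go right to column $x_i'$ and up to $(x_i',n)$. These $2k$ paths are disjoint. In the alternating part, they occupy consecutive pairs of diagonals. After each step to the right there is an edge from $Y_i$ to $Y_{i+1}$, and before each such step there is an edge from $Y_{i+1}$ to $Y_i$. Allowing four steps for each rung, we find successive rungs for the wall sequence on $Y_1,\dots,Y_k$.

Extend the paths $Y_i$ along the strands, and add the $2k$ closing paths. If these preserve the order, every $Y_i$ lies on its own cycle. If they reverse it, we get $k$ disjoint cycles, the $i$-th containing $Y_i$ and $Y_{2k+1-i}$. In both cases we have a wall.
\end{proof}

\subsection{Moving pebbles}
Consider one block, with its clusters renumbered $S_1,\dots,S_\lambda$. Let $K\subseteq A_t$ have size $m$. An ordered pair $(a,b)$ of distinct vertices of $K$ is \emph{good} for $K$ if the part of the chain from $S_t$ to $S_\lambda$ contains a $K$--$B_\lambda$ linkage of order $m$, together with a rung from the path starting at $a$ to the path starting at $b$.

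The permutations realised by clusters are analysed in \cite{CILNS} by means of permutation patterns. We use a monotone count instead, and an easy case of pebble motion on graphs (compare \cite{Wilson}).

\begin{lemma}\label{lem:good}
If the digraph is wall-free, then in every block all pairs are good for every set $K\subseteq A_1$ of size $m$.
\end{lemma}
\begin{proof}
Let $\beta_t(K)$ be the number of pairs that are not good for $K\subseteq A_t$, and let $\beta_t$ be its maximum over $K$. A linkage through $S_t$ from $K\subseteq A_t$ onto $K'\subseteq A_{t+1}$ defines a bijection under which preimages of good pairs are good. Such a linkage exists for all $K$ and $K'$. Hence
\[
 \beta_t\le\beta_{t+1}(K')\le\beta_{t+1}<m^2\qquad\text{for all }K'.
\]
By the choice of $\lambda$, there is $t_0$ with $\beta_{t_0}=\beta_{t_0+6n+1}$. So $\beta_t(K)$ has the same value for all $K$ and all $t$ with $t_0<t\le t_0+6n+1$. For $t_0<t\le t_0+6n$, every bijection as above is therefore an isomorphism between the digraphs of good pairs.

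Let $\Gamma$ be the rung graph of these $6n$ clusters, and identify each $A_t$ with the set of strands. Following the strands shows that the digraph $D(K)$ of good pairs for a set $K$ of $m$ strands does not depend on $t$ in this range. It has an edge, since a path between two strands of $K$ contains a rung of the linkage $K$.

Place a pebble on each vertex of $K$ in $\Gamma$, and move one pebble along an edge to a free vertex. Let $K'$ be the new position. The rung belonging to this edge gives a linkage from $K$ to $K'$ or from $K'$ to $K$, so in either case the move is an isomorphism from $D(K)$ to $D(K')$. It now suffices to find a position $K$ whose pebbles can be permuted arbitrarily by such moves. For then $D(K)$ is complete, and $\beta_1\le\beta_{t_0}=0$.

Take a spanning tree of $\Gamma$ and a vertex $z_0$ whose deletion from the tree leaves components of size at most $w/2=6n$. If all vertices within distance $n$ of $z_0$ in the tree had degree at most two in $\Gamma$, then $z_0$ would be the middle of a bare path on $2n+3$ vertices, contrary to Lemma~\ref{lem:bare}. Let $z$ be a vertex of degree at least three in $\Gamma$ that is nearest to $z_0$ in the tree. Deleting $z$ from the tree leaves components of size at most $7n$. Partition them further into connected sets, each containing exactly one neighbour of $z$ in $\Gamma$. There are at least three such sets.

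Call a smallest set the \emph{buffer}. The sets other than the buffer and a largest one contain at least $(5n-1)/2\ge3m$ vertices. So the sets other than the buffer can be divided into two groups with at least $m$ vertices each. Each group works as a stack for $m$ pebbles: we fill it from $z$ in order of decreasing distance, and empty it by reversing the moves.

Let $K$ be the position with all pebbles on the first stack. Move $i-1$ pebbles to the second stack, the next one to the buffer, and one more to the second stack. Then return the pebble in the buffer, followed by those on the second stack. This exchanges the $i$-th and $(i+1)$-st pebbles and fixes the others. These exchanges generate all permutations.
\end{proof}

\subsection{Completing the proof}

\begin{proof}[Proof of Theorem~\ref{thm:wall}]
Suppose that the digraph is wall-free. By Lemma~\ref{lem:good}, we can build disjoint paths $Y_0,\dots,Y_k$ block by block, with one rung of any prescribed type in each block. In the first $2k(k-1)$ blocks we prescribe the wall sequence. In the other $2k(k+1)$ blocks we prescribe, for $j=0,\dots,k$ in turn, first all types $(j,i)$ with $i\ne j$ and then all types $(i,j)$ with $i\ne j$. Add a closing linkage from the ends of the $Y_i$ to their starts.

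For $1\le i\le k$, let a token $i$ travel along $Y_i$ through the first group of blocks. Its \emph{target} is the path whose end is joined by the closing linkage to the start of $Y_i$. In the second group of blocks, a token may use a rung to move to the one unoccupied path. At stage $j$, do nothing if $Y_j$ is not a target. Otherwise vacate $Y_j$ if it is occupied, and then move to $Y_j$ the token whose target it is. That token is not moved again.

So all tokens end on their targets. Their routes and the closing paths form $k$ disjoint cycles, and the $i$-th cycle contains the part of $Y_i$ in the first group of blocks. Together with the rungs of the wall sequence they form a wall, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main-wl} and~\ref{thm:main}]
Take $w,\ell$ from Theorem~\ref{thm:wall}, then $W=\tO(k^{46})$ and $\Lambda$ from Theorem~\ref{thm:closed}, and then $N=\tO(Wk^9)=\tO(k^{55})$ from Theorem~\ref{thm:chain}. If a wall-free digraph had a well-linked set of size $N$, these three theorems would give a wall in one of its subdivisions, which is impossible. This proves Theorem~\ref{thm:main-wl}. Theorem~\ref{thm:main} follows by Lemma~\ref{lem:well-linked}.
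\end{proof}

\section{Conclusion}

We have shown that directed tree-width $k^{55}\operatorname{polylog}k$ forces a cylindrical wall of order $k$. The best known lower bound is $\Omega(k^2\log k)$, inherited from undirected graphs \cite{RST}, so the correct exponent remains open.

Up to logarithmic factors, our bound is the product $k^9\cdot w\ell^4\cdot(w^2\ell)^2$ with $w=k^2$ and $\ell=k^6$. The first factor pays for the initial chain, the second for Lemma~\ref{lem:dense}, and the third for keeping the return linkage away from the final chain. Thus every factor of $k$ saved in the length required by Theorem~\ref{thm:wall} would lower the exponent by six. That theorem is the natural place to look for a further improvement.

\end{document}
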